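\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}\newcommand{\BV}{\mathbb V}
\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}\newcommand{\CS}{\mathcal S}\newcommand{\CU}{\mathcal U}
\newcommand{\CW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}\newcommand{\fn}{\mathfrak n}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\bs}{\backslash}\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
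\newcommand{\s}{\medskip\noindent}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Arithmetic of modular forms on $G_2$]{Rationality, Integrality and a $q$-Expansion Principle for Modular Forms on $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Main Results}
\subsection{Introduction}

The split group $G_2$ has no Shimura variety. It does have a class of modular forms, singled out by Gan-Gross-Savin \cite{GGS} following \cite{GW} and \cite{W}. Their Fourier coefficients are indexed by totally real binary cubic forms, and their Fourier expansion was made explicit by Pollack \cite{P1}. The coefficients are defined by transcendental integrals. A basic problem is whether they have the properties which algebraic geometry supplies for holomorphic forms: a rational structure, bounded denominators, a $q$-expansion principle, and a Sturm bound modulo $p$.

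The best earlier result known to us is due to Pollack \cite{P2}. Using theta lifts from compact $F_4$, he showed that the cusp forms of \emph{even} weight $k\geq 6$ have a basis with cyclotomic coefficients. For the quaternionic groups of type $F_4$ and $E_n$ he proved algebraicity in \cite{P3} by an automatic convergence theorem in the spirit of Bruinier-Raum \cite{BR}. That proof uses Fourier-Jacobi coefficients of half-integral weight. On $G_2$ these involve only cubic forms with a rational root, so they miss every cubic field.

Here we prove all four properties for cusp forms of every weight and level (Theorems \ref{rat} and \ref{qexp}), with two restrictions. The Sturm bound modulo $p$ controls the cubic forms which are not divisible by $p$, and in weight one we bound denominators only for such cubic forms. We also characterize the Fourier coefficients of cusp forms algebraically (Theorem \ref{conv}).

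\medskip

We first describe the case of level one. A cusp form $\varphi$ of weight $k$ for $G_2(\BZ)$ has a coefficient $A_w$ for each integral binary cubic form $w$ of discriminant $\Delta(w)>0$.

\begin{thm}\label{A}
Let $k\geq 2$. The space of cusp forms of weight $k$ for $G_2(\BZ)$ has a basis whose Fourier coefficients are integers. Moreover there is a constant $D=D(k)$ such that the following holds for every prime $p$ and every $\varphi$ with integer coefficients: if $p\mid A_w$ whenever $\Delta(w)\leq D$, then $p\mid A_w$ for all $w$ not divisible by $p$.
\end{thm}

The main new ingredient is a family of relations which does involve irreducible cubic forms. The simplest of them says that
\begin{equation}\label{simple}
\sum_{n>0}\Big(\sum_{d\in\BZ}A_{-t^3+nt+d}\Big)q^n
\end{equation}
is an elliptic cusp form of weight $3k+1$.

\s{\bf Example}. For the form of weight $6$, computations of Pollack by the method of \cite{P2} give, up to a scalar, the coefficients $-7$, $15$, $1680$, $1620$, $48600$ at $t^3-t$, $t^3-2t-1$, $t^3-2t$, $t^3-3t$, $t^3-3t-1$. So \eqref{simple} begins $-7q+1710q^2+98820q^3$. These are the first terms of the weight $19$ cusp form $-\eta^{24}(4E_6\theta+3E_4\theta_1)$, where $\theta=\sum q^{x^2+xy+y^2}$ and $\theta_1=E_2\theta-12q\,d\theta/dq$. This check plays no role in the proofs.

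\medskip

We obtain the relations by finding archimedean test vectors for a Fourier-Jacobi integral of the kind studied by Ginzburg-Rallis-Soudry \cite{GRS}. We treat at the same time the descent to half-integral weight, which is due to Pollack (see \cite{P3}, and \cite{BHLS} for $G_2$). The idea of proving convergence through a quantitative Sturm bound also comes from \cite{P3}. In our situation that bound has to be uniform in the weight, and it is combined with a Farey dissection in the variable $d$.

\s{\bf Notations}. Let $\BA=\BR\times\BA_f$ be the ad\`ele ring of $\BQ$, and $\psi=\psi_\infty\psi_f$ the character of $\BQ\bs\BA$ with $\psi_\infty(x)=e(x)=e^{2\pi ix}$. Let $G$ be the Chevalley group of type $G_2$, with simple roots $\alpha$ (long) and $\beta$ (short), and highest root $\delta=2\alpha+3\beta$. For a root $\gamma$ we have the Chevalley vector $E_\gamma$, the root group $U_\gamma=\{x_\gamma(u)\}$, and $S_\gamma=\langle U_{\pm\gamma}\rangle\cong\SL_2$. We choose signs so that $\Ad(x_\beta(t))E_\alpha=\sum_{j=0}^3t^jE_{\alpha+j\beta}$. Let $B_\alpha\subset S_\alpha$ be the Borel subgroup containing $U_\alpha$. Put $\CK=G(\wh\BZ)$, and let $\CK(L)$ be its principal congruence subgroup of level $L$.

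Let $P=MN$ and $Q$ be the standard maximal parabolic subgroups containing $S_\beta$ and $S_\alpha$ respectively. Then $M\cong\GL_2$ acts on the center $U_\delta$ of $N$ by a character $\nu$. It acts on $W=\mathrm{Hom}(N,\mathbb G_a)$ by $(wm)(n)=w(mnm^{-1})$. We identify $w\in W$ with the binary cubic form $(a,b,c,d)$ given by
$$P_w(t):=w(x_\beta(t)x_\alpha(1)x_\beta(-t))=at^3+bt^2+ct+d.$$
Then $S_\beta$ acts by linear substitutions, and
\begin{equation}\label{action}
w\,\alpha^\vee(r)=(a/r,b,cr,dr^2),\quad \nu(\alpha^\vee(r))=r,\quad w\,\delta^\vee(r)=rw,\quad \Delta(wm)=\nu(m)^2\Delta(w).
\end{equation}
For $\Delta(w)>0$ put
$$H(w)=b^2-3ac,\qquad z(w)=\frac{2b^3-9abc+27a^2d}{2H(w)^{3/2}}.$$
Both are invariant under $U_\beta$ and $\alpha^\vee$, and
\begin{equation}\label{syz}
27a^2\Delta=4H^3(1-z^2).
\end{equation}
The number $H(w)$ is the value at $(1,0)$ of the Hessian of $w$, a positive definite quadratic form of discriminant $-3\Delta$. We call $w$ \emph{reduced} if its Hessian is reduced. The successive minima $H_1=H(w)\leq H_2$ then satisfy $H_1H_2\leq\Delta$, so that $H(w)\leq\Delta^{1/2}$ and $a^2\leq H(w)$.

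\subsection{Rationality and the $q$-Expansion Principle}

Let $K_\infty=(\SU(2)\times\SU(2))/\pm1$ be the subgroup of $G(\BR)$ fixed by the Chevalley involution, the first factor belonging to a long root. Write $\fg=\fk\oplus\fp$ for the complexified Lie algebra, so that $\fp=\BC^2\boxtimes\Sym^3\BC^2$. For $k\geq1$ let $\BV_k=\Sym^{2k}\BC^2\boxtimes 1$. The Schmid operator $D_k$ is the $\fp$-gradient followed by the contraction $\BV_k\otimes\fp\to\Sym^{2k-1}\BC^2\boxtimes\Sym^3\BC^2$. Its symbol is injective, so its solutions are real analytic.

A \emph{cusp form of weight $k$} is a cuspidal automorphic form $\varphi:G(\BQ)\bs G(\BA)\to\BV_k$ such that $\varphi(gh)=h^{-1}\varphi(g)$ for $h\in K_\infty$, and $D_k\varphi=0$. Let $S_k$ be the space of these, and $S_k(L)$ its finite-dimensional subspace of $\CK(L)$-invariants.

We recall the main theorem of \cite{P1}. For $0\neq w\in W(\BR)$, consider the $K_\infty$-equivariant functions $G(\BR)\to\BV_k$ of moderate growth which are killed by $D_k$ and transform under $N(\BR)$ on the left by $e(w(n))$. They form a line $\BC\CW_w$ if all roots of $w$ are real, and they vanish otherwise. The generators satisfy
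\begin{equation}\label{Weq}
\CW_w(mg)=\nu(m)^k|\nu(m)|\,\CW_{wm}(g),\qquad m\in M(\BR).
\end{equation}
On the single orbit $\Delta>0$ this determines them up to a common scalar, which we fix. The \emph{Fourier coefficients} $A_w=A_w(\,\cdot\,;\varphi)$ are defined by
$$\varphi_w(g):=\int_{N(\BQ)\bs N(\BA)}\varphi(ng)\psi(-w(n))\,dn=A_w(g_f)\CW_w(g_\infty).$$
Since $\varphi$ is bounded, \eqref{Weq} shows that $A_w=0$ unless $\Delta(w)>0$, and that $A_w\ll\Delta(w)^{(k+1)/2}$. We have
\begin{equation}\label{F1}
A_w(ng)=\psi_f(w(n))A_w(g),\qquad A_{w\gamma}(g)=\nu(\gamma)^k|\nu(\gamma)|A_w(\gamma g)
\end{equation}
for $n\in N(\BA_f)$ and $\gamma\in M(\BQ)$. So the $A_w$ are determined by their values on $\CK$. In level $L$ these values vanish unless $w\in L^{-1}W(\BZ)$. Expanding $\varphi$ along the abelian group $U_{\alpha+3\beta}U_\delta$, on which $S_\alpha$ acts by its standard representation, gives
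\begin{equation}\label{exp}
\varphi(g)=\sum_{w:\,a=0}\varphi_w(g)+\sum_{\gamma\in B_\alpha(\BZ)\bs S_\alpha(\BZ)}\ \sum_{w:\,a\neq0}\varphi_w(\gamma g).
\end{equation}
Thus the complete Fourier expansion of $\varphi|_{G(\BR)}$ at one cusp consists of the numbers $A_w(\gamma)$ with $\gamma\in S_\alpha(\BZ)$.

For $\sigma\in\Aut(\BC)$ let $t_\sigma=\delta^\vee(\chi(\sigma))\in\CK$, where $\chi$ is the cyclotomic character.

\begin{thm}[Rationality and Integrality]\label{rat}
Let $k\geq1$ and $L\geq1$.
\begin{enumerate}
\item For $\varphi\in S_k$ and $\sigma\in\Aut(\BC)$ there is $\varphi^\sigma\in S_k$ with $A_w(g;\varphi^\sigma)=\sigma(A_w(t_\sigma^{-1}g;\varphi))$. The space $S_k(L)$ has a basis whose coefficients $A_w(g)$, $g\in\CK$, lie in $\BQ(\zeta_L)$. All Hecke eigenvalues on $S_k(L)$ are algebraic.
\item If $k\geq2$, there is such a basis with coefficients in $\BZ[\zeta_L]$.
\end{enumerate}
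\end{thm}

Forms of weight one are not cohomological, so for them the algebraicity of the eigenvalues is not available from Betti cohomology.

\begin{thm}[$q$-Expansion Principle and Sturm Bound]\label{qexp}
Let $k\geq1$ and $\varphi\in S_k(L)$. Let $p$ be a prime and $|\cdot|_p$ any extension of the $p$-adic absolute value to $\BC$.
\begin{enumerate}
\item If $p\nmid L$, then
$$\sup_{w,\ g\in G(\BA_f^{p})}|A_w(g)|_p=\sup_{w,\ \gamma\in S_\alpha(\BZ)}|A_w(\gamma)|_p.$$
\item There is $D=D(k,L)$, independent of $p$, such that for all $g\in\CK$ and all $w$ with $Lw\notin pW(\BZ)$,
$$|A_w(g)|_p\leq\max\{|A_{w'}(g')|_p:\ \Delta(w')\leq D,\ g'\in\CK\}.$$
\end{enumerate}
\end{thm}

\s{\bf Remark}. Part (1) says that integrality, or vanishing modulo $p$, can be read off from the expansion at one cusp. The term $\gamma=1$ alone is not enough. Indeed, if $U_\delta(\wh\BZ)$ acts on $\varphi$ by a non-trivial character, then all $A_w(1)$ vanish. Theorem \ref{A} is the case $L=1$ of Theorems \ref{rat} (2) and \ref{qexp} (2).

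\subsection{The Algebraic Description of Cusp Forms}

We use two Jacobi groups $U\rtimes S$ inside $G$. Each comes with an abelian subgroup $X\subset U$, a weight $\kappa$, and for every $r\in\BQ^\times$ an affine subspace $\Omega_r\subset W$:
$$\begin{array}{c|c|c|c|c|c}
\text{type}&\text{roots of }U&S&X&\Omega_r&\kappa\\ \hline
2&\beta,\ \alpha+\beta,\ \alpha+2\beta,\ \alpha+3\beta,\ \delta&S_\alpha&U_\beta&\{(0,r,0,n)\}&k+\frac12\\
3&-\alpha,\ \beta,\ \alpha+2\beta,\ \alpha+3\beta,\ \delta&S_{\alpha+\beta}&U_{-\alpha}U_\beta&\{(r,0,n,d)\}&3k+1
\end{array}$$
In type $3$, $U$ is a Heisenberg group with center $U_{\alpha+3\beta}$. In type $2$, $U/U_{\alpha+3\beta}U_\delta$ is a Heisenberg group with center $U_{\alpha+2\beta}$. In both cases $U=YX$ with $Y=U\cap N$, and all $w\in\Omega_r$ agree on $Y$. We write elements of $X$ as $x_\beta(t)x_{-\alpha}(s)$, with $s=0$ in type $2$.

Let $\wt S$ denote the metaplectic double cover. Let $\omega=\omega_r$ be the Weil representation of $U\rtimes\wt S$ on the functions $\Phi$ on $U$ which satisfy $\Phi(yu)=\psi(-w(y))\Phi(u)$ and are Schwartz on $X$.

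From now on $r<0$ unless stated otherwise. Then the coordinate $n=n(w)$ is positive when $\Delta(w)>0$. Let $C_j$ be the orthogonal polynomials on $[-1,1]$ for the weight $(1-z^2)^{k-1/2}$, with $C_j(1)=1$. In type $3$ put
$$h_j(w)=\Big(\frac{4n^3}{27|r|}\Big)^{j/2}C_j(z(w))\in\BQ[n,d],\qquad j\geq0.$$
In type $2$ we allow only $j=0$, and $h_0=1$. For a family $A=(A_w)$ and $\Phi\in\CS(X(\BA_f))$ define
$$\Theta_{r,j}(g)=\sum_{w\in\Omega_r(\BQ)}h_j(w)A_w(g)\,e(n(w)\tau),\qquad \Theta_{r,j}(g,\Phi)=\int_{X(\BA_f)}\Theta_{r,j}(xg)\Phi(x)\,dx,$$
where $X(\wh\BZ)$ has volume one. For $m\in\frac12\BZ$ let $\mathcal C_m$ be the space of holomorphic elliptic cusp forms of weight $m$ and arbitrary congruence level, with the usual action of $\wt S(\BA_f)$.

\begin{defn}
A \emph{formal cusp form} of weight $k$ is a family of functions $A_w:G(\BA_f)\to\BC$, indexed by the $w\in W(\BQ)$ with $\Delta(w)>0$ and right invariant under some $\CK(L)$, which satisfies \eqref{F1} and the following condition. For both types, all $r<0$ and all $j$,
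\begin{equation}\label{F2}
\Theta_{r,j}(g)\in\mathcal C_{\kappa+3j},\qquad h\cdot\Theta_{r,j}(g,\Phi)=\Theta_{r,j}(hg,\omega(h)\Phi)\quad(h\in\wt S(\BA_f)).
\end{equation}
\end{defn}

No growth condition is imposed.

\begin{thm}[Automatic Convergence]\label{conv}
For every $k\geq1$, the map $\varphi\mapsto(A_w)$ is a bijection from $S_k$ onto the space of formal cusp forms of weight $k$.
\end{thm}

\section{Reduction to Local Theory}

In this section we deduce the theorems from one archimedean statement, Proposition \ref{test}. Implied constants may depend on $k$ and $L$.

\subsection{Fourier-Jacobi Integrals}

Fix a type and $r<0$, and let $\fs$ be the complexified Lie algebra of $S$. A vector $v\in U(\fg)\otimes_{U(\fk)}\BV_k^\vee$ gives scalar functions $\CW_{w}^v$ and $\varphi^v$, by differentiating on the right and taking a component. Let $\CS_0$ be the dense subspace of $\wt{\SO}(2)$-finite vectors in $\CS(X(\BR))$. The $\fs$-module
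$$\CU=(U(\fg)\otimes_{U(\fk)}\BV_k^\vee)\otimes\CS_0$$
is the sum of its weight spaces. For $u=v\otimes\Phi_\infty\in\CU$ and $w\in\Omega_r(\BR)$ with $\Delta(w)>0$, put
$$J_u(w,h)=\int_{X(\BR)}\CW^v_w(xh)(\omega(h)\Phi_\infty)(x)\,dx,\qquad J_u(w)=J_u(w,1).$$
Let $u$ have weight $m$, and let $h\in\wt S(\BR)$ have Iwasawa coordinates $(\tau,\vartheta)$, with $y=\mathrm{Im}\,\tau$. Then
\begin{equation}\label{scale}
J_u(w,h)=e(n\,\mathrm{Re}\,\tau)\,e^{im\vartheta}\,y^{\kappa/2}J_u(w_y),\qquad w_y=(r,0,ny,dy^{3/2})\ \text{ or }\ (0,r,0,ny).
\end{equation}
To see the exponent in type $3$, note that the diagonal element has $\nu=y^{3/2}$ and sends $\Phi_\infty(s,t)$ to $y\,\Phi_\infty(y^{3/2}s,y^{1/2}t)$. So \eqref{Weq} gives the power $y^{3(k+1)/2-1}$. In type $2$ one gets $y^{(k+1)/2-1/4}$ in the same way.

\begin{prop}[Test Vectors]\label{test}
For each $j$ there is $u_j\in\CU$ of weight $\kappa+3j$ with $J_{u_j}(w)=h_j(w)e^{-2\pi n}$. These vectors generate the $\fs$-module $\CU$ modulo the vectors $u$ for which $J_u(w,h)$ vanishes identically.
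\end{prop}

This is proved in section 3. Now let $A$ be a family of some level satisfying \eqref{F1}. Say that $A$ has \emph{polynomial growth} if $A_w(g)\ll\|w\|^{O(1)}$ for $g$ in compact sets. Put $\varphi_w=A_w\CW_w$ and, for any $r\neq0$,
$$\varphi_{[r]}(g)=\sum_{\xi\in X(\BQ)}\ \sum_{w\in\Omega_r(\BQ)}\varphi_w(\xi g).$$

\begin{lem}\label{FJ}
Suppose that $A$ has polynomial growth.
\begin{enumerate}
\item The series \eqref{exp} and all its derivatives converge absolutely to functions of moderate growth.
\item Condition \eqref{F2} holds for a given type, a given $r<0$ and all $j$ if and only if $\varphi_{[r]}$ is left $S(\BQ)$-invariant.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose representatives $\gamma$ whose norm is comparable to that of their bottom row. Let $m\in M(\BR)$ be the upper triangular Iwasawa component of $\gamma g_\infty$. Up to factors of size polynomial in $\|g_\infty\|$, it is $\alpha^\vee(\|\gamma\|^{-1})$. If $a\neq0$, or $\gamma=1$, then \eqref{action} gives
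$$\|wm\|\gg\|g_\infty\|^{-O(1)}\max(\|\gamma\|,\ \|w\|\,\|\gamma\|^{-2}).$$
The claim follows from the exponential decay \eqref{decay} of $\CW_w$.

(2) The function $\varphi_{[r]}$ is left $U(\BQ)$-invariant. Let $\theta$ be the theta function of $\omega$. For $u=v\otimes\Phi_\infty$, $g\in G(\BA_f)$ and $h\in\wt S(\BA)$, unfolding $\theta$ gives
\begin{equation}\label{unfold}
\begin{aligned}
f_u(h)&:=\int_{U(\BQ)\bs U(\BA)}\varphi_{[r]}^v(u'hg)\,\theta(u'h,\Phi_\infty\otimes\Phi)\,du'\\
&=\sum_{w\in\Omega_r(\BQ)}J_u(w,h_\infty)\int_{X(\BA_f)}A_w(xh_fg)(\omega(h_f)\Phi)(x)\,dx.
\end{aligned}
\end{equation}
By \eqref{scale}, with $m=\kappa+3j$,
$$f_{u_j}(h)=y^{m/2}e^{im\vartheta}\,\Theta_{r,j}(h_fg,\omega(h_f)\Phi)(\tau).$$
All these series have positive exponents only. So \eqref{F2} says exactly that the $f_{u_j}$ are left $S(\BQ)$-invariant for all $g$ and $\Phi$. By Proposition \ref{test}, this is equivalent to the invariance of every $f_u$.

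If $\varphi_{[r]}$ is invariant, so is every $f_u$. Conversely suppose that every $f_u$ is invariant, and let $\gamma\in S(\BQ)$. Then the function $u'\mapsto\varphi^v_{[r]}(\gamma u'g)-\varphi^v_{[r]}(u'g)$ pairs to zero with all theta functions. By the Stone-von Neumann theorem it vanishes. Hence $\varphi_{[r]}(\gamma\,\cdot)-\varphi_{[r]}$ vanishes to infinite order along $G(\BA_f)$. It is killed by $D_k$, so it is real analytic on the connected group $G(\BR)$. Therefore it is zero.
\end{proof}

\subsection{Coefficients of the Descents}

Let $A$ be a formal cusp form of level $L$. Put
$$b_{r,j}(n;g)=\sum_{w\in\Omega_r(\BQ),\ n(w)=n}C_j(z(w))A_w(g).$$
Up to a constant factor, the $n$-th coefficient of $\Theta_{r,j}(g)$ is $n^{3j/2}b_{r,j}(n;g)$.

\begin{lem}\label{coef}
Let $g\in\CK$.
\begin{enumerate}
\item Let $x=x_\beta(t)x_{-\alpha}(s)\in X(\BA_f)$, and let $q$ be the denominator of $s$. There are $t_0\in\BQ$ and $g'\in\CK$ such that for all $w\in\Omega_r(\BQ)$,
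$$A_w(xg)=(\text{a root of unity})\cdot q^{-k-1}A_{w'}(g'),\qquad w'=w\,x_\beta(t_0)\alpha^\vee(q).$$
In type $3$, $w'$ has leading coefficient $r/q$ and $H(w')=3|r|n$. In type $2$, $\Delta(w')=4|r|^3n$. Moreover $A_w(xg)=0$ unless $s,t\in(6Lr)^{-1}\wh\BZ$ and $n\in(12L^2r)^{-1}\BZ$.
\item Fix rational $a<0$, $b$, $c$ with $H=b^2-3ac>0$, and let $w$ run over the forms $(a,b,c,d)$. Let $u\in\BQ$ have denominator $q$. Then, in type $3$,
$$\sum_de(-ud)\,C_j(z(w))A_w(g)=q^{k+1}\,b_{aq,j}\Big(\frac{H}{3|a|q};\ x_\beta\Big(\frac b{3aq}\Big)x_{-\alpha}(s)g'\Big)$$
for some $s\in q^{-1}\BZ$ and $g'\in\CK$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Iwasawa decomposition in $S_\alpha$ gives $x_{-\alpha}(s)\in U_\alpha(\BA_f)\alpha^\vee(q)\CK$. Choose $t_0\in t+q^{-1}\wh\BZ$ rational. Then $x\in N(\BA_f)x_\beta(t_0)\alpha^\vee(q)\CK$, and we apply \eqref{F1}. The last assertion follows because $A_{w'}(g')=0$ unless $w'\in L^{-1}W(\BZ)$.

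(2) Write $w=w_0x_\beta(b/3a)$ with $w_0\in\Omega_a(\BQ)$. By \eqref{F1},
$$e(-ud)A_w(g)=A_{w_0}(x_\beta(b/3a)x_\alpha(u)g).$$
In $S_\alpha(\BQ)$ we have $x_\alpha(u)=\alpha^\vee(1/q)x_{-\alpha}(s)\gamma$, where $s\in q^{-1}\BZ$ and $\gamma\in S_\alpha(\BZ)$ has top row $(q,qu)$. Move $\alpha^\vee(1/q)$ to the left, and use \eqref{F1} and \eqref{action}.
\end{proof}

\subsection{The Sturm Bound}

For $F\in\mathcal C_m$ let $\|F\|_p$ be the supremum of $|\cdot|_p$ on its coefficients. This supremum is attained and is multiplicative in $F$. We use two classical facts.
\begin{itemize}
\item[(a)] If $h\in\wt S(\wh\BZ)$ has trivial component at $p$, then $\|h\cdot F\|_p=\|F\|_p$ (\cite{DR}, VII.3.12).
\item[(b)] If $F$ is modular for a congruence subgroup of index $I$, then $\|F\|_p$ is attained at an exponent at most $mI/12$ (\cite{St}).
\end{itemize}
They are usually stated for integral weight and algebraic coefficients. They extend to complex coefficients by using a basis which stays independent modulo the prime, and to half-integral weight by taking powers.

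\begin{lem}\label{padic}
There is $B=B(k,L)$ with the following property. In type $3$, let $r\in L^{-1}\BZ$ satisfy $|Lr|_p\geq|2|_p$, and let $x\in X(\BA_f)$ have $s_p\in\BZ_p$ and $t_p\in\frac16\BZ_p$. Then for $g\in\CK$,
$$\|\Theta_{r,0}(xg)\|_p\leq\max\{|A_{w'}(g')|_p:\ g'\in\CK,\ a'<0,\ |a'|_p=|r|_p,\ H(w')\leq3B|r|\},$$
where $a'$ is the leading coefficient of $w'$.
\end{lem}

\begin{proof}
Consider the forms $\Theta_{r,0}(x'g')$ with $x'_p=x_p$ and $g'\in\CK$. By Lemma \ref{coef} (1) this family is finite. Let $F$ be a member of largest norm $\mu$; we may assume $\mu>0$. We have $F=\Theta_{r,0}(g',\Phi)$, where $\Phi$ is the characteristic function of $x'X(L\wh\BZ)$ divided by its volume.

The vector $\Phi_p$ is fixed up to sign by a principal congruence subgroup of level $p^e$. We may take $e=0$ if $p\nmid6L$. For the other primes $e$ is bounded, because $r$ and $x_p$ lie in compact sets. At primes different from $p$, the Weil representation preserves the functions with $p$-integral values. So by \eqref{F2}, for $\gamma\in\Gamma(p^e)$ the form $F|\gamma$ is a $p$-integral combination of members of the family. By (a) it has norm $\mu$.

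Take $B\geq\kappa[\SL_2(\BZ):\Gamma(p^e)]/12$. Suppose that all coefficients of exponent at most $B$ in the family are smaller than $\mu$. Let $F$ be modular for a subgroup of index $I$ in $\Gamma(p^e)$. The product of its $I$ translates is a form of weight $\kappa I$ for $\Gamma(p^e)$, of norm $\mu^I$. Its coefficients of exponent at most $BI$ are smaller than $\mu^I$, which contradicts (b). So $\mu$ is attained at an exponent $n\leq B$, and Lemma \ref{coef} (1) finishes the proof.
\end{proof}

\begin{prop}\label{sturm}
Theorem \ref{qexp} (2) holds for formal cusp forms of level $L$.
\end{prop}

\begin{proof}
Let $\Sigma_p(T)$ be the set of $w\in L^{-1}W(\BZ)$ with $\Delta>0$, $a<0$, $|La|_p\geq|2|_p$ and $H(w)\leq T$. By \eqref{F1} we may always replace $w$ by an $S_\beta(\BZ)$-equivalent form, since $g$ runs over all of $\CK$.

The values of a cubic form on $\BZ^2$ generate the $\BZ$-module $(a,d,b+c,2b)$. So do its values at the four vectors $(1,0)$, $(0,1)$, $(1,\pm1)$. Hence every $w\in L^{-1}W(\BZ)$ with $Lw\notin pW(\BZ)$ is equivalent to a member of some $\Sigma_p(T)$. By \eqref{syz}, $\Delta$ is bounded on $\Sigma_p(T)$ for bounded $T$. It therefore suffices to bound $|A_w(g)|_p$, for $w\in\Sigma_p(T)$ and $T$ large, by coefficients indexed by $\Sigma_p(T/2)$ or by forms of bounded discriminant. Put $R=T/(6B|a|)$, and let $R_0$ be a large constant.

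\emph{Case 1: $R\geq R_0$.} Fix $a,b,c$ and consider
$$\sum_{d}e(-ud)A_{(a,b,c,d)}(g).$$
By \eqref{syz}, this is a Laurent polynomial in $e(-u/L)$ whose exponents lie in an interval of length $O(T^{3/2}/a^2)=O(R^2T^{-1/2})$. Evaluate it at the roots of unity of order at most $R$ and prime to $p$. By Lemmas \ref{coef} (2) and \ref{padic}, these values are bounded by coefficients indexed by $\Sigma_p(3B|a|R)=\Sigma_p(T/2)$. There are $\gg R^2$ such roots of unity, uniformly in $p$, and their differences are $p$-adic units. For $R_0$ and $T$ large, Lagrange interpolation gives the same bound for each $A_{(a,b,c,d)}(g)$.

\emph{Case 2: $R<R_0$.} Now \eqref{syz} gives $\Delta(w)\leq c_0T$ for a constant $c_0$. Pass to an equivalent reduced form. If $H_1\geq6c_0$, then $H_2\leq T/6$, and the Hessian is at most $T/2$ at each of the four vectors above. At one of them the cubic form takes its $p$-adically largest value. So $w$ is equivalent to a member of $\Sigma_p(T/2)$.

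Suppose finally that $H_1<6c_0$. If the reduced form has $a\neq0$, then $\Delta$ is bounded, by \eqref{syz}. If it has $a=0$, then $b^2=H_1$ is bounded, and we may take $b<0$. Then $A_w(g)$ is a coefficient of a type $2$ form $\Theta_{b,0}(x_\beta(c/2b)g)$. By \eqref{F2} this form has bounded level. Apply (b) and Lemma \ref{coef} (1).
\end{proof}

\subsection{Growth of Formal Cusp Forms}

The interpolation used above is badly conditioned for the complex absolute value. We replace it by a Farey dissection, and this is where the relations with $j>0$ are needed.

\begin{lem}\label{arch}
Let $r\in L^{-1}\BZ$, $\ell=12L^2|r|$, $m=\kappa+3j$ and $n_0=2m+\log\ell$. For $x\in X(\BA_f)$ and $g\in\CK$,
$$|b_{r,j}(n;xg)|\ll(\ell\,n_0(1+n))^{O(1)}\max\{|b_{r,j}(n';x'g')|:\ n'\leq n_0,\ x'\in X(\BA_f),\ g'\in\CK\},$$
uniformly in $r$ and $j$.
\end{lem}

\begin{proof}
View $(x,g)\mapsto\Theta_{r,j}(xg)(\tau)$ as a vector $F(\tau)=\sum F_ne(n\tau)$ in $L^2(X(\BA_f)\times\CK)$. By Lemma \ref{coef} (1), it has $\ell^{O(1)}$ distinct components and its exponents lie in $\ell^{-1}\BZ_{>0}$. Since $\omega$ is unitary, \eqref{F2} shows that $y^{m/2}\|F(\tau)\|$ is $\SL_2(\BZ)$-invariant. Let $\mu$ be its maximum, which is attained at some $y\geq\sqrt3/2$.

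Put $E=\max_{t>0}t^{m/2}e^{-2\pi t}=(m/4\pi e)^{m/2}$. The integral formula for Fourier coefficients gives $n^{-m/2}\|F_n\|\leq\mu/E$. Also $t^{m/2}e^{-2\pi t}\leq Ee^{-\pi t}$ for $t\geq m$. At the point where the maximum is attained, we get
$$\mu\leq\sum_nn^{-m/2}\|F_n\|\,(ny)^{m/2}e^{-2\pi ny}\leq\ell n_0E\max_{n'\leq n_0}n'^{-m/2}\|F_{n'}\|+\mu\sum_{n>n_0}e^{-2n}.$$
The last sum is less than $1/2$. Hence for every $n$,
$$n^{-m/2}\|F_n\|\leq2\ell n_0\max_{n'\leq n_0}n'^{-m/2}\|F_{n'}\|.$$
Up to a common constant, the components of $n^{-m/2}F_n$ are $n^{-\kappa/2}b_{r,j}(n;xg)$. The lemma follows.
\end{proof}

\begin{prop}\label{growth}
Every formal cusp form has polynomial growth.
\end{prop}

\begin{proof}
Let $\mu(T)$ be the maximum of $|A_w(g)|$ over $g\in\CK$ and over the reduced $w$ with $H(w)\leq T$ and $\Delta(w)\leq T^4$. We show that for large $T$,
\begin{equation}\label{rec}
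\mu(T)\leq T^{O(1)}\mu(T^{4/5}).
\end{equation}
Iterating gives $\mu(T)\ll T^{O(1)}$. Since $H\leq\Delta^{1/2}$ for reduced forms, this proves the proposition for $g\in\CK$, and other $g$ are handled by translating $A$. Let $w$ be one of the forms counted by $\mu(T)$.

Suppose that $a=0$. We may assume $b<0$, and we have $b^2\leq T$. Lemmas \ref{arch} and \ref{coef} (1) in type $2$ bound $A_w(g)$ by $T^{O(1)}$ times coefficients of discriminant $O(T^{3/2}\log T)$. These are counted by $\mu(T^{4/5})$.

Suppose that $a\neq0$; we may assume $a<0$. Put $H=H(w)$ and $R=H^{3/2}/a^2\gg1$. Keep $a,b,c,g$ fixed and let $d$ run over its $O(R)$ possible values. Let $\mu_0$ be the maximum of $|A_{(a,b,c,d)}(g)|$. There is a real $u_0$ such that
$$\mu_0\leq\Big|\sum_de(-u_0d)A_{(a,b,c,d)}(g)\Big|.$$
By Dirichlet's theorem, $u_0=u+\varepsilon$, where $u\in\BQ$ has denominator $q\ll R^{1/2}$ and $|\varepsilon|\leq q^{-1}R^{-1/2}$. As a function of $z=z(a,b,c,d)$, the factor $e(-\varepsilon d)$ is $e^{i\lambda z}$ times a constant of modulus one, with $|\lambda|\leq R^{1/2}/q$.

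Expand $e^{i\lambda z}=\sum\gamma_jC_j(z)$. We have $|C_j|\leq1$ on $[-1,1]$, and the $L^2$-norm of $C_j$ is $\gg(j+1)^{-k}$. Since $C_j$ is orthogonal to the Taylor polynomial of degree $j-1$,
$$\gamma_j\ll(j+1)^k\min(1,|\lambda|^j/j!).$$
So for some $j_0\ll R^{1/2}/q+\log T$, the terms with $j>j_0$ contribute at most $\mu_0/2$. By Lemma \ref{coef} (2),
$$\mu_0\leq T^{O(1)}\max_{j\leq j_0}|b_{aq,j}(H/(3|a|q);xg')|$$
for some $x\in X(\BA_f)$ and $g'\in\CK$. By Lemmas \ref{arch} and \ref{coef} (1), this is at most $T^{O(1)}$ times the maximum of the coefficients indexed by forms $w'$ with non-zero leading coefficient and
$$H(w')\ll|a|q\,(R^{1/2}/q+\log T)\ll|a|R^{1/2}\log T\leq T^{3/4}\log T.$$
By \eqref{syz}, $\Delta(w')\ll H(w')^3$. So the reduced forms equivalent to these $w'$ are counted by $\mu(T^{4/5})$. This proves \eqref{rec}.
\end{proof}

\subsection{Proof of Main Results}

\s{\bf Proof of Theorem \ref{conv}}. Let $\varphi\in S_k$. By \eqref{exp}, $\varphi_{[r]}$ is its Fourier coefficient along $U_{\alpha+3\beta}$ in type $3$, and along $U_{\alpha+2\beta}U_{\alpha+3\beta}U_\delta$ in type $2$. The characters involved are fixed by $S$, so $\varphi_{[r]}$ is $S(\BQ)$-invariant. Thus $(A_w)$ is a formal cusp form by Lemma \ref{FJ}. It determines $\varphi$ by \eqref{exp}.

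Conversely let $A$ be a formal cusp form. By Proposition \ref{growth} and Lemma \ref{FJ}, the series \eqref{exp} defines a $K_\infty$-equivariant function $\varphi$ of moderate growth, killed by $D_k$. It has an infinitesimal character, because the $\CW_w$ share one by uniqueness and \eqref{Weq}. Each $\varphi_{[r]}$ with $r<0$ is $S(\BQ)$-invariant. Translating by $\delta^\vee(-1)$ gives the same for $r>0$.

Let $\varphi^{(a)}$ be the sum of the $\varphi_w$ with leading coefficient $a$. By \eqref{F1}, both $\varphi^{(0)}$ and $\sum_{a\neq0}\varphi^{(a)}$ are invariant under the rational Borel subgroup. So the second term of \eqref{exp} is $Q(\BQ)$-invariant. The first term $\varphi^{(0)}$ is the sum of the $\varphi_{[r]}$ of type $2$, so it is also $Q(\BQ)$-invariant.

Next represent $B_\alpha(\BQ)\bs S_\alpha(\BQ)$ by the elements $x_{-\alpha}(s)$ and a Weyl element $s_\alpha$. Since $\varphi^{(0)}(g)=\varphi^{(0)}(s_\alpha g)$, we obtain
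$$\varphi(g)=\sum_w\varphi_w(s_\alpha g)+\sum_{r\neq0}\varphi_{[r]}(g),$$
with $\varphi_{[r]}$ of type $3$. Both sums are invariant under $S_{\alpha+\beta}(\BQ)=s_\alpha^{-1}S_\beta(\BQ)s_\alpha$. This group and $Q(\BQ)$ generate $G(\BQ)$, so $\varphi$ is automorphic. Its constant term along $U_\delta$ is $\sum_w\varphi_w$. Hence its Fourier coefficients are the $A_w$. It is cuspidal, because no $w$ with $a=b=c=0$ occurs. \qed

\s{\bf Proof of Theorem \ref{qexp}}. Part (2) is Proposition \ref{sturm}. For (1), let $Q^1$ be the derived group of $Q$, and for $g\in G(\BA_f^p)$ put
$$\CN(g)=\sup\{|A_w(yg)|_p:\ w\in W(\BQ),\ y\in Q^1(\BA_f^p)\}\in[0,\infty].$$
By \eqref{F1} and strong approximation, $\sup_w|A_w(\cdot)|_p$ is left invariant under $N(\BA_f)$, $S_\beta(\BA_f)$ and $\alpha^\vee(\BZ_{(p)}^\times)$. Together with the Iwasawa decomposition in $S_\alpha$, this shows that $\CN(1)$ is the right hand side of (1). We must prove that $\CN$ is constant. For $\ell\neq p$, the groups $Q^1(\BQ_\ell)$ and $S_{\alpha+\beta}(\BZ_\ell)$ generate $G(\BQ_\ell)$. So it suffices to show that $\CN(hg)\leq\CN(g)$ for $h\in S_{\alpha+\beta}(\BZ_\ell)$.

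The set $B_\alpha(\BZ_{(p)})U_{-\alpha}(\BZ_{(p)})$ is dense in $S_\alpha(\BA_f^p)$. Also, any $w$ can be given a negative leading coefficient by an element of an arbitrarily deep congruence subgroup of $S_\beta(\BZ)$. Hence it suffices to bound $A_w(xhg)$ for $w=(r,0,n,d)$ with $r<0$, and $x=x_\beta(t)x_{-\alpha}(s)$ with $t\in\BQ$ and $s\in\BA_f^p$.

Choose a large prime $\ell'\neq\ell,p$. By orthogonality of characters modulo $\ell'$, the number $A_w(xhg)$ is a $p$-integral combination of the $n$-th coefficients of the type $3$ forms $\Theta_{r,0}(x_\alpha(u)xhg)$, $u\in\ell'^{-1}\BZ_{\ell'}$. Write $x_\alpha(u)x=x_\ell y$, where $y$ has trivial component at $\ell$ and so commutes with $h$. Let $\Phi$ be the normalized characteristic function of a small neighborhood of $x_\ell$ in $X(\BA_f)$. By \eqref{F2},
$$\Theta_{r,0}(x_\ell hyg)=h\cdot\Theta_{r,0}(yg,\omega(h^{-1})\Phi).$$
Here $\Theta_{r,0}(yg,\omega(h^{-1})\Phi)$ is a $p$-integral combination of the forms $\Theta_{r,0}(x'yg)$ with $x'\in X(\BQ_\ell)$. These have norm at most $\CN(g)$, since $x'y\in U_\beta(\BA_f)Q^1(\BA_f^p)$. We conclude by (a). \qed

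\s{\bf Proof of Theorem \ref{rat}}. (1) Write $t=t_\sigma$ and $A_w^\sigma(g)=\sigma(A_w(t^{-1}g))$. The family $A^\sigma$ satisfies \eqref{F1}, because $t$ is central in $M$ and $\sigma(\psi_f(x))=\psi_f(\chi(\sigma)x)$. Let $\Theta^\sigma$ denote the series attached to it. Since $h_j$ has rational coefficients,
$$\Theta^\sigma_{r,j}(g,\Phi)=\sigma\big(\Theta_{r,j}(t^{-1}g,\Phi^*)\big),\qquad \Phi^*(u):=\sigma^{-1}(\Phi(tut^{-1})),$$
where $\sigma$ acts on $q$-expansions coefficientwise.

This action preserves $\mathcal C_m$ (\cite{Sh}, \cite{SS}). Conjugation by $t$ multiplies the positive root group of $S$ by $\chi(\sigma)$. So for integral $m$, the reciprocity law for $q$-expansions (\cite{Sh}, Chapter 6) reads
$$\sigma(t^{-1}ht\cdot F)=h\cdot\sigma(F).$$
For half-integral $m$ the same holds up to a scalar independent of $F$, as one sees by taking powers. Likewise, $\Phi\mapsto\Phi^*$ carries the action of $u\in U(\BA_f)$ to that of $t^{-1}ut$. By Schur's lemma it carries $\omega(h)$ to a multiple of $\omega(t^{-1}ht)$.

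Therefore $\Theta^\sigma_{r,j}$ satisfies \eqref{F2} up to a scalar depending only on $h$. Unless $\Theta^\sigma_{r,j}=0$, this scalar is a smooth character of $\wt S(\BA_f)$. It is trivial, because the local groups are perfect. So $A^\sigma$ is a formal cusp form, and $\varphi^\sigma$ exists by Theorem \ref{conv}.

If $\sigma$ fixes $\zeta_L$, then $t_\sigma\in\CK(L)$, and $\sigma$ acts on the values $A_w(g)$, $g\in\CK$, one by one. A finite-dimensional space of functions which is stable under $\Aut(\BC/\BQ(\zeta_L))$ has a basis with values in $\BQ(\zeta_L)$. Finally, $\varphi\mapsto\varphi^\sigma$ commutes with $G(\BA_f)$. So the spectrum of a double coset operator on $S_k(L)$ is a finite set stable under $\Aut(\BC)$, and hence consists of algebraic numbers.

(2) Let $k\geq2$. Then $\CW_w$ is the Whittaker function of the quaternionic discrete series $\pi_k$ (\cite{W}, \cite{GGS}), so by \eqref{exp} every cusp form generates copies of $\pi_k$. The infinitesimal character of $\pi_k$ is that of the algebraic representation $V$ of highest weight $(k-2)\delta$. Hence $S_k(L)$ embeds, compatibly with Hecke operators, in the Betti cohomology $H^4$ of level $\CK(L)$ with coefficients in $V$. Now $p^{2k-4}\delta^\vee(p)^{\pm1}$ preserves an admissible lattice in $V$. So for every prime $p$, the Hecke operator at $p$
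$$T_p=p^{2k-4}\,[\CK(L)\,\delta^\vee(p)\,\CK(L)]$$
satisfies a monic polynomial over $\BZ$ on $S_k(L)$.

The $T_p$ with $p\nmid L$ are commuting normal operators. By (1), it suffices to show that a common eigenform $\varphi$ with coefficients in a number field has bounded denominators. After scaling, Theorem \ref{qexp} (2) shows that for every $p$, the value $A_w(g)$ is $p$-integral when $Lw\notin pW(\BZ)$.

First let $p\nmid L$, and let $w\in L^{-1}W(\BZ)$ and $g\in\CK$. We may take $g_p=1$. Write the double coset as a union of cosets $nmG(\BZ_p)$, with $n\in N(\BQ_p)$ and $m\in M(\BZ[1/p])$, and let $i=\mathrm{ord}_p\nu(m)\leq2$. By \eqref{F1}, such a coset contributes
$$\pm p^{2k-4-i(k+1)}\psi_f(w(n))A_{wm}(g')$$
to $A_w(g;T_p\varphi)$, for some $g'\in\CK$. There are three possibilities.
\begin{itemize}
\item For $i=2$ there are $p^6$ cosets, with $m=\delta^\vee(p)$ and $n\in N(\BZ_p)$. Together they give $A_{pw}(g')$.
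\item For $i=1$, $m$ lies in $M(\BZ_p)\alpha^\vee(p)M(\BZ_p)$. The coroot $\alpha^\vee$ has weights $2,1,0,-1,1$ on $N$. So the $N(\BZ_p)$-orbits of these cosets have size divisible by $p^4$, and the total factor is divisible by $p^{k-1}$.
\item For $i\leq0$ the factor is an algebraic integer.
\end{itemize}
Thus $A_{pw}(g')$ is an integral combination of coefficients whose discriminants have smaller valuation at $p$. By induction all coefficients are $p$-integral.

Now let $p\mid L$. Replacing $\varphi$ by its finitely many translates under $G(\BZ_p)$, we may take $g_p=1$. By the Iwahori factorization only the $p^6$ cosets with $i=2$ occur. So $A_{p^ew}(g')=A_w(g;T_p^e\varphi)$, where $g\mapsto g'$ is a bijection. The forms $T_p^e\varphi$ span a finitely generated group. Theorem \ref{qexp} (2), applied to its generators, bounds the denominators at $p$. \qed

\section{Local Theory}

\s{\bf Notations.} In this section all groups are groups of real points unless indicated otherwise. We fix a type and $r<0$, and put $\Omega^+=\{w\in\Omega_r(\BR):\Delta(w)>0\}$. Let $\CO\subset\fg$ be the complex orbit of the long root vectors. We write $g\xi$ for $\Ad(g)\xi$.

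\subsection{An Integral for the Whittaker Function}

The following description of $\CW_w$ is a form of the twistor construction of Gross-Wallach \cite{GW}. Contour integrals of this kind also appear in \cite{NPV}.

Let $\lambda(\xi)$ be the coefficient of $E_{-\delta}$ in $\xi\in\fg$. The open set $\lambda\neq0$ in $\CO$ is $\BC^\times N(\BC)E_{-\delta}$. Grade $\fg$ by $\delta^\vee$. For $w\in W$ there is a real linear form $l_w$ on $\fg$, depending only on the component of degree $-1$, such that $l_w(nE_{-\delta})=w(n)$. On the open set put
$$F_w(\xi)=\lambda(\xi)^{-k-1}e\big(l_w(\xi)/\lambda(\xi)\big).$$
For $n\in N$ and $m\in M$ we have
\begin{equation}\label{Feq}
F_w(nm\xi)=e(w(n))\nu(m)^{k+1}F_{wm}(\xi).
\end{equation}
Identify the first factor of $\fk$ with $\Sym^2\BC^2$. Its non-zero nilpotent elements $v^2$ lie in $\CO$.

\begin{lem}\label{twistor}
Let $w\neq0$ have only real roots. There are paths $\gamma(w,g)$ in $\mathbb P(\BC^2)$, joining the two zeros of $\lambda(gv^2)$, such that we may take
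\begin{equation}\label{int}
\CW_w(g)=\int_{\gamma(w,g)}F_w(gv^2)\,v^{2k}\,(v\wedge dv).
\end{equation}
The integrand decays exponentially at both ends. Let $g=nmh$ with $n\in N$, $m\in M$ and $h\in K_\infty$. For $\|w\|$ bounded below, $\CW_w(g)$ and each of its derivatives in $g$ and $w$ is
\begin{equation}\label{decay}
\ll(\|g\|\,\|w\|)^{O(1)}\exp(-c_1\|wm\|),\qquad c_1>0.
\end{equation}
\end{lem}

\begin{proof}
The orbit $K_\infty E_\delta$ spans $\fg$, so $\lambda$ is a non-zero real form on the first factor of $\fk$. The nilpotent elements of this factor with $\lambda=1$ are therefore
$$\xi(\zeta)=\xi_0+\zeta\xi_+-\zeta^{-1}\bar\xi_+,\qquad \zeta\in\BC^\times,$$
where $\xi_0$ is real, $\xi_+$ is nilpotent, and $\lambda(\xi_+)=0$.

The circle $\SO(2)\subset S_\beta$ fixes $\lambda$. So it fixes $\xi_0$ and acts on $\xi_+$ by a character. Its weights in degree $-1$ are $\pm1,\pm3$, whence $l_w(\xi_0)=0$. The component of $\xi_+$ in degree $-1$ is non-zero, since the complexified Lie algebra of $P\cap K_\infty$ has no non-zero nilpotent elements. Long roots take only the values $0,\pm3$ on $\beta^\vee$, so $\xi_+$ has weight $\pm3$. Thus $\eta:=l_w(\xi_+)$ is a fixed non-zero multiple of $P_w(\pm i)$. Factoring $P_w$ over $\BR$ shows that $|\eta|\asymp\|w\|$.

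For $g=1$ the integrand in \eqref{int} is a constant times
$$e(\eta\zeta-\bar\eta/\zeta)\,\xi(\zeta)^k\,d\zeta/\zeta.$$
Let $\gamma(w,1)$ be the ray $\zeta=i\rho|\eta|/\eta$, $0<\rho<\infty$. The components of the integral are then non-zero constants times $(|\eta|/\eta)^jK_j(4\pi|\eta|)$ for $|j|\leq k$, where $K_j$ is the Bessel function. For $g=nmh$ with $m$ in the identity component $M^0$, put $\gamma(w,g)=h^{-1}\gamma(wm,1)$. Then \eqref{Feq} gives the equivariance under $N$, $M^0$ and $K_\infty$, as well as \eqref{decay}.

Apply $D_k$ under the integral sign. Contraction against $v^{2k}$ leaves only the derivatives along $v\otimes\Sym^3\BC^2\subset\fp$. These elements commute with $v^2$, so the result is zero. By the uniqueness theorem of \cite{P1}, the integral is a multiple of $\CW_w$. Since $M^0$ acts transitively on $\Delta>0$, the multiple is constant there.
\end{proof}

\subsection{Local Fourier-Jacobi Integrals}

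Let $E,F$ be the standard root vectors of $\fs$, so that a vector of weight $m$ is one on which $E-F$ acts by $im$. Define a differential operator on $\Omega_r$ by
$$\CL=\begin{cases}
\kappa\partial_n+n\partial_n^2,&\text{in type }2;\\[2pt]
\kappa\partial_n+n\partial_n^2+3d\,\partial_n\partial_d-\dfrac{n^2}{3r}\,\partial_d^2,&\text{in type }3.
\end{cases}$$
These are the Dunkl Laplacians \cite{Du} of types $A_1$ and $A_2$ with parameter $k$, written in terms of the basic invariants.

\begin{prop}\label{sl2}
For $u\in\CU$, we have on $\Omega^+$
$$J_{Eu}=2\pi in\,J_u,\qquad J_{Fu}=-(2\pi i)^{-1}\CL J_u.$$
\end{prop}

\begin{proof}
The first formula follows from \eqref{scale}. For the second, write $\hbar=2\pi i$. Let $\omega^\vee$ be the dual of $\omega$, realized on the functions on $U$ which transform under $Y$ by $e(w(y))$. The operator $\omega^\vee(F)$ is right differentiation by a quadratic element $Q_F$ of the enveloping algebra of the Heisenberg group, its center acting by the given character. The element $F^\sharp=F-Q_F$ commutes with the Heisenberg group. Integration by parts gives, for $u=v\otimes\Phi_\infty$,
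$$J_{Fu}(w)=\int_X(F^\sharp\CW^v_w)(x)\Phi_\infty(x)\,dx.$$
For $\xi\in\CO$, let $f_\xi(g)=F_w(g\xi)$, a function on an open subset of $U\rtimes S$. By Lemma \ref{twistor} it suffices to prove that
\begin{equation}\label{PDE}
F^\sharp f_\xi=-\hbar^{-1}\CL f_\xi\qquad\text{on }U.
\end{equation}
This identity is holomorphic in $\xi$ and in the variable in $U(\BC)$. Since $F^\sharp$ commutes with $U$, we need only check it on representatives for the orbits of $\BC^\times U(\BC)$ in a dense subset of $\CO$.

\emph{Type $3$.} There is an open orbit, that of $\xi=[E_\alpha,E_{-\delta}]$, and $S$ fixes this vector. We have $x_{-\alpha}(s)\xi=s\,x_\alpha(1/s)E_{-\delta}$, and $U_\beta$ fixes $E_{-\delta}$. So
$$\Psi(s,t):=f_\xi(x_\beta(t)x_{-\alpha}(s))=s^{-k-1}e\big((rt^3+nt+d)/s\big),$$
and $F^\sharp f_\xi=-\omega^\vee(F)\Psi$.

The torus of $S$ acts through $\omega^\vee([E,F])=3s\partial_s+t\partial_t+2$. By weights, $\omega^\vee(E)$ is a combination of $s\partial_t$ and $t^2$, and $\omega^\vee(F)$ is a combination of $t\partial_s$ and $\partial_t^2$. Since $E$ kills $\xi$, \eqref{Feq} gives $\omega^\vee(E)\Psi=-\hbar n\Psi$. This identity and the commutation relation force
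$$\omega^\vee(E)=-s\partial_t+3r\hbar t^2,\qquad \omega^\vee(F)=-3t\partial_s-(3r\hbar)^{-1}\partial_t^2.$$
Therefore
$$\omega^\vee(F)\Psi=\Big((3k+1)\frac ts+\frac{\hbar}{s^2}\Big(nt^2+3d\,t-\frac{n^2}{3r}\Big)\Big)\Psi.$$
As $\partial_n\Psi=\hbar(t/s)\Psi$ and $\partial_d\Psi=(\hbar/s)\Psi$, the right hand side is $\hbar^{-1}\CL\Psi$.

\emph{Type $2$.} We may take $\xi=x_\alpha(y)E_{-\delta}$ with $y\in\BC$. Then $\Psi(t):=f_\xi(x_\beta(t))=e((rt^2+n)y)$. As above we find
$$\omega^\vee([E,F])=t\partial_t+\tfrac12,\qquad\omega^\vee(E)=r\hbar t^2,\qquad\omega^\vee(F)=-(4r\hbar)^{-1}\partial_t^2.$$
Since $x_{-\alpha}(\varepsilon)\xi=(1+\varepsilon y)\,x_\alpha(y/(1+\varepsilon y))E_{-\delta}$, we get
$$Ff_\xi=-\big((k+1)y+\hbar(rt^2+n)y^2\big)\Psi,\qquad \omega^\vee(F)\Psi=-\big(\tfrac12y+\hbar rt^2y^2\big)\Psi.$$
The difference is $-(\kappa y+\hbar ny^2)\Psi=-\hbar^{-1}\CL\Psi$. This proves \eqref{PDE}.
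\end{proof}

\subsection{Test Vectors}

\begin{proof}[Proof of Proposition \ref{test}]
In type $3$ use the coordinates $n=\rho^2$ and $z=\cos3\phi$ on $\Omega^+$, with $0<\phi<\pi/3$. Then
$$4\CL=\partial_\rho^2+\frac{6k+1}{\rho}\partial_\rho+\frac1{\rho^2}\big(\partial_\phi^2+6k\cot(3\phi)\,\partial_\phi\big).$$
Put $d\mu=\rho^{6k+1}(\sin3\phi)^{2k}\,d\rho\,d\phi$ in type $3$, and $d\mu=n^{k-1/2}\,dn$ in type $2$. The operator $\CL$ is symmetric for $d\mu$ on functions which are smooth up to the boundary and rapidly decreasing with their derivatives; the boundary terms vanish since $k\geq1$. Each $J_u$ is such a function, by \eqref{decay} and the rapid decay of $\Phi_\infty$.

Let $L_i^{(\cdot)}$ denote the Laguerre polynomials. Separation of variables shows that the functions
$$h_j(w)\,L_i^{(\kappa+3j-1)}(4\pi n)\,e^{-2\pi n},\qquad i\geq0,$$
form an orthogonal basis of $L^2(\Omega^+,d\mu)$. They are eigenfunctions of $2\pi n-\CL/2\pi$, with eigenvalues $\kappa+3j+2i$. Let $\fs$ act on functions by the operators of Proposition \ref{sl2}. For fixed $j$, these functions span an irreducible $\fs$-module $\mathcal D_j$ of lowest weight $\kappa+3j$.

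If $u$ has weight $m$, Proposition \ref{sl2} gives $(2\pi n-\CL/2\pi)J_u=mJ_u$. So $J_u$ is a combination of the finitely many basis functions with eigenvalue $m$. Thus $u\mapsto J_u$ is an $\fs$-map $\CU\to\bigoplus_j\mathcal D_j$. By \eqref{scale}, $J_u(w,h)$ vanishes identically for $u$ in its kernel. It remains to show that the map is onto.

The $\mathcal D_j$ are pairwise non-isomorphic. So if the map is not onto, there is a $j$ such that every $J_u$ is orthogonal to $h_je^{-2\pi n}$. Then for every $v$, the function
$$x\longmapsto\int_{\Omega^+}\CW_w^v(x)\,h_j(w)e^{-2\pi n}\,d\mu(w)$$
on $X$ pairs to zero with $\CS_0$. It is continuous and of polynomial growth, so it vanishes, in particular at $x=1$. Applying elements of $U(\fn)$ to $v$ multiplies $\CW_w^v(1)$ by arbitrary polynomials in $w$. Hence all moments of the measure $\CW_w(1)h_j(w)e^{-2\pi n}d\mu(w)$ vanish. By \eqref{decay} this measure decays exponentially in $\|w\|$, so it is zero. But the middle component of $\CW_w(1)$ is a non-zero multiple of $K_0(4\pi|\eta|)>0$. This contradiction completes the proof.
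\end{proof}

\end{document}
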